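\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremmain}{Main Theorem}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Euc}{\mathrm{Euc}}
\newcommand{\Sinf}{S^1_\infty}

\begin{document}

\title{Marked length spectral rigidity for $\CAT(0)$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}: We prove that any two locally $\CAT(0)$ metrics on a closed orientable surface of genus at least two with the same marked length spectrum differ by an isometry isotopic to the identity. The curvature bound is needed for only one of the metrics. The other may be any length metric of finite area with Euclidean tangent planes almost everywhere. In particular, a nonpositively curved surface is determined by its marked length spectrum among all Riemannian metrics.

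\section{Introduction}

Throughout, $S$ is a closed orientable surface of genus at least two, and a \emph{metric} on $S$ is a length metric inducing its topology. We identify two metrics if some isometry between them is isotopic to the identity. The \emph{marked length spectrum} $\Lambda(d)$ assigns to each free homotopy class of closed curves the least $d$--length of a representative. A family of metrics on which $\Lambda$ is injective is called \emph{spectrally rigid}.

Write $\CAT(S)$ for the family of all locally $\CAT(0)$ metrics. Call a point $y$ \emph{Euclidean} for a metric $d$ if $(S,\lambda d,y)$ converges to $(\R^2,0)$ in the pointed Gromov--Hausdorff sense as $\lambda\to\infty$. Let $\Euc(S)$ be the family of metrics whose set $N$ of non-Euclidean points satisfies
\[
\HH^1(N)=0,\qquad\text{or else}\qquad \HH^2(N)=0\ \text{ and }\ \HH^2(S)<\infty,
\]
where $\HH^k$ is Hausdorff measure. This family contains all continuous Riemannian metrics, all Riemannian cone metrics with arbitrary cone angles, and all of $\CAT(S)$.

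\begin{theoremmain}
Let $d_0\in\CAT(S)$ and $d\in\Euc(S)$. If $\Lambda(d_0)=\Lambda(d)$, then $d_0=d$. In particular, $\CAT(S)$ is spectrally rigid.
\end{theoremmain}

Otal \cite{Otal} and Croke \cite{Croke} proved that negatively curved Riemannian metrics are spectrally rigid. Croke, Fathi and Feldman \cite{CFF}, building on Fathi \cite{Fathi}, allowed one metric to be nonpositively curved and the other to have no conjugate points. Among singular metrics, Hersonsky and Paulin \cite{HP} treated negatively curved cone metrics, Duchin, Leininger and Rafi \cite{DLR} treated quadratic differential metrics, and Bankovic and Leininger \cite{BL} treated all nonpositively curved Euclidean cone metrics. The closest result to ours is that of Constantine \cite{Con}, who answered a question of \cite{BL} by proving rigidity for nonpositively curved Riemannian metrics with finitely many cone points. His second metric may be a cone metric with cone angles greater than $2\pi$, without conjugate points, and with strips of total volume zero. Recently Finamore and Leguil \cite{FL} proved rigidity for the $\CAT(0)$ doubles of Sinai billiard tables. In another direction, Guillarmou, Lefeuvre and Paternain \cite{GLP} proved that smooth Anosov metrics are spectrally rigid.

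The Main Theorem goes beyond \cite{CFF,BL,Con} in two ways. First, $d_0$ has no regularity assumption: its cone points may be dense, and its curvature may be carried by curves or by a Cantor set. Second, nothing is assumed about the curvature, the cone angles or the conjugate points of $d$. To our knowledge this second feature is new even when both metrics are smooth; for flat tori the analogous statement is due to Bangert \cite{Bangert}. Neither hypothesis can simply be dropped. There are non-Riemannian metrics, even smooth Finsler ones, with the marked length spectrum of a hyperbolic metric \cite{Bon93,CS}. And a Riemannian metric with a large bubble on a thin neck can be altered on the bubble without changing $\Lambda$.

The proof follows Otal's plan \cite{Otal}: lengths determine a Liouville current, and an averaging argument shows that angles are preserved. The difficulty is that $d$ has no geodesic flow, and its minimizing geodesics might branch or miss open sets. We therefore work only with Busemann functions. The key fact is that the current of a $\CAT(0)$ surface gives measure zero to any family of pairwise touching geodesics. This yields a Crofton formula for $d$, which replaces the absence of conjugate points. Like \cite{FL}, we average over pairs of crossing geodesics and use the current to control where they cross. The cyclic order of gradients of distance-like functions is an idea we take from Ivanov \cite{Iv}.

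Section~\ref{sec:geod} matches the Busemann functions of the two metrics. Section~\ref{sec:currents} constructs their common current and proves the Crofton formula. Section~\ref{sec:angles} defines angles for $d$ and compares them with those of $d_0$. The isometry is built in Section~\ref{sec:end}, and Section~\ref{sec:questions} describes what remains open.

\section{Length metrics and their geodesics}\label{sec:geod}

Let $\Gamma=\pi_1(S)$. Let $X$ and $Y$ denote the universal cover $\widetilde S$ with the lifts of $d_0\in\CAT(S)$ and of $d$, and let $W$ stand for either one. Until Section~\ref{sec:angles}, $d$ is an arbitrary metric. Geodesics are always minimizing and have unit speed. Fix an orientation and a base point $o\in\widetilde S$. All sets that we measure are Borel or analytic.

Both $X$ and $Y$ are proper, geodesic and Gromov hyperbolic, and they have the same compactification, a closed disk $\widetilde S\cup\Sinf$. We use the following standard facts; see \cite[III.H]{BH}. Geodesics whose ends converge to distinct points $\xi,\eta\in\Sinf$ subconverge, as arcs in the disk, to a geodesic from $\xi$ to $\eta$. Geodesics whose ends converge to the same point of $\Sinf$ shrink to that point. For all $\xi\ne\eta$ there are $\gamma_n\in\Gamma$ with $\gamma_n^{-1}o\to\xi$ and $\gamma_no\to\eta$, and then $\gamma_n\to\eta$ uniformly on compact subsets of the disk that omit $\xi$.

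\subsection{$\CAT(0)$ geometry}

Every geodesic segment in $X$ extends to a bi-infinite geodesic \cite[II.5.12]{BH}. The space of directions $\Sigma_x$ at $x\in X$ is a circle of length at least $2\pi$, and the rescalings of $X$ at $x$ converge to the cone over $\Sigma_x$. The length equals $2\pi$ for all but countably many $x$; see \cite{AZ,Resh,CHRT}. We call these points \emph{regular}. They are Euclidean, so $\CAT(S)\subset\Euc(S)$.

Each $\xi\in\Sinf$ has a unique Busemann function $b_\xi$ on $X$ with $b_\xi(o)=0$. It is convex and depends continuously on $\xi$, as does the direction at $x$ of the ray to $\xi$ \cite[II.8, II.9]{BH}. If a geodesic $\alpha$ ends at $\alpha^+\in\Sinf$ and $\alpha(t)$ is regular, the first variation formula gives
\begin{equation}\label{E:firstvar}
-(b_\xi\circ\alpha)'(t)=\cos\angle_{\alpha(t)}(\alpha^+,\xi).
\end{equation}

Call a ray $r$ in $X$ \emph{wide} if, for some $\epsilon\in(0,1]$, the Euclidean region
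\[ Q_\epsilon=\{(s,u)\mid 0\le u\le\epsilon\min(s,1)\} \]
embeds isometrically in $X$ with $(s,0)\mapsto r(s)$. For fixed $\epsilon$ this is a closed condition. The next lemma replaces the fact, known for cone metrics \cite{Con}, that flat strips have volume zero.

\begin{lemma}\label{L:wide}
If $x$ is regular, the directions of wide rays from $x$ form a null set in $\Sigma_x$.
\end{lemma}
\begin{proof}
The interior of an embedded $Q_\epsilon$ is open in $X$, by invariance of domain. The segments issuing from its corner fill an arc of directions, starting at the direction of the ray. A geodesic whose direction is interior to this arc is tangent to one of the segments. So it lies in $Q_\epsilon$ at first, and then follows that segment for as long as the segment remains in the interior. Fix $\epsilon$, and let $A\subset\Sigma_x$ be the set of directions of wide rays for which this arc runs counterclockwise. The clockwise case is the same.

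Since $S$ carries no nonsingular flat metric, there is $R_0$ such that every ball of radius $R_0$ in $X$ contains a point with no flat neighborhood. Given $v\in\overline A$ and a large $R$, choose such a point $x'$ within $R_0$ of the point at distance $R$ along a ray with direction $v$. Then $d_0(x,x')\le 2R$, and by comparison the direction $v'$ of $x'$ is within $2R_0/R$ of $v$. The open arc of length $\epsilon/4R$ ending at $v'$ misses $A$, since otherwise $x'$ would be interior to a copy of $Q_\epsilon$. As this holds for all large $R$, $v$ is not a density point of $\overline A$. Hence $\overline A$ is null.
\end{proof}

\subsection{Busemann functions}

A \emph{Busemann function at $\xi$} on $W$ is a locally uniform limit $b$ of functions $d(\cdot,z_n)+\mathrm{const}_n$ with $z_n\to\xi$. It is $1$--Lipschitz. A \emph{$b$--ray} is a ray along which $b$ decreases at unit speed. There is a $b$--ray from every point, and every $b$--ray converges to $\xi$. If a $b$--ray from $y$ meets a $b'$--ray from $y'$ at $z$, then
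\begin{equation}\label{E:monge}
b(y')-b(y)\le d(y',z)-d(y,z)\le b'(y')-b'(y).
\end{equation}

\begin{lemma}\label{L:planar}
Let $y,y'\in W$.
\begin{enumerate}
\item[(a)] Let $b_1,\dots,b_4$ be Busemann functions at four cyclically ordered points, and put $f_i=b_i(y')-b_i(y)$. Then $\min(f_1,f_3)\le\max(f_2,f_4)$.
\item[(b)] Let $r_i$ and $r_i'$ be rays from $y$ and $y'$ to $\xi_i$, where $\xi_1,\xi_2,\xi_3$ are distinct. Then $r_i$ meets $r_j'$ for some $i\ne j$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the path formed by a $b_1$--ray and a $b_3$--ray from $y$ must meet the path formed by a $b_2$--ray and a $b_4$--ray from $y'$. Now apply (\ref{E:monge}).

If (b) fails, consider the loop formed by $r_i$, $r_j$ and the boundary arc between $\xi_i$ and $\xi_j$ that avoids the third point $\xi_k$. It misses $r'_k$, so it has winding number zero about $y'$. But the three such loops, suitably oriented, add up to $\Sinf$.
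\end{proof}

Let $b,b'$ be Busemann functions at $\xi\ne\eta$ vanishing at $o$, defined by sequences $z_n,z_n'$. The segments $[z_n,z_n']$ subconverge to a geodesic on which $b+b'$ is minimal, and
\begin{equation}\label{E:gromov}
\min(b+b')=\lim\big(d(z_n,z_n')-d(o,z_n)-d(o,z_n')\big).
\end{equation}
For any normalization of $b$ and $b'$, a \emph{$(b,b')$--line} is a bi-infinite geodesic on which $b+b'$ is minimal and $b'$ decreases at unit speed. At any minimum point of $b+b'$, any $b$--ray and any $b'$--ray join to form such a line. Suppose that $b''$ is a Busemann function at a third point, and that a $b''$--ray from $y$ meets a $(b,b')$--line at $z$. Then
\begin{equation}\label{E:sandwich}
b'(y)-b''(y)\le b'(z)-b''(z)\le\min(b+b')-\min(b+b'').
\end{equation}

\subsection{Matching the two metrics}

From now on $\Lambda(d_0)=\Lambda(d)$. Let $\G$ be the space of ordered pairs of distinct points of $\Sinf$, and define a continuous function on $\G$ by
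\[ c(\xi,\eta)=\min_X(b_\xi+b_\eta). \]
The first part of the next proof is a version of Otal's recovery of cross-ratios from lengths.

\begin{proposition}\label{P:match}
One can choose a Busemann function $b_\xi$ on $Y$ at each $\xi\in\Sinf$, continuously in $\xi$, so that $\min_Y(b_\xi+b_\eta)=c(\xi,\eta)$ on $\G$. Moreover, $k(\gamma,\xi)=b_{\gamma\xi}(\gamma y)-b_\xi(y)$ takes the same value for all $y\in X\sqcup Y$.
\end{proposition}
\begin{proof}
Let $Z$ be the set of $\xi$ at which $Y$ has two Busemann functions with nonconstant difference. For $\xi\in Z$ there are such functions $b,b'$, points $y,y'$ in a fixed countable dense set, and a rational $q$ with
\[ b(y')-b(y)>q>b'(y')-b'(y). \]
By (\ref{E:monge}) and Lemma~\ref{L:planar}(b), each triple $(y,y',q)$ serves at most two points $\xi$. So $Z$ is countable. For distinct $\xi,\eta\notin Z$, let $\hat b_\xi$ be the Busemann function vanishing at $o$, and put $\hat c(\xi,\eta)=\min(\hat b_\xi+\hat b_\eta)$ and $\Delta=\hat c-c$.

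Write $|\gamma|_W$ for the distance from $o$ to $\gamma o$ in $W$. The stable length $\tau(\gamma)=\lim|\gamma^j|_W/j$ is determined by $\Lambda$, so it is the same in $X$ and $Y$. Suppose $\gamma_n^{-1}o\to\xi$ and $\gamma_no\to\eta$. Then $\gamma_n^jo\to\eta$ uniformly in $j\ge1$, so (\ref{E:gromov}) gives
\[ |\gamma_n^{j+1}|_Y-|\gamma_n^j|_Y=d(\gamma_n^{-1}o,\gamma_n^jo)-d(o,\gamma_n^jo)=|\gamma_n|_Y+\hat c(\xi,\eta)+o(1) \]
uniformly in $j$. Thus $\tau(\gamma_n)=|\gamma_n|_Y+\hat c(\xi,\eta)+o(1)$. The same holds in $X$ with $c$, and so
\[ |\gamma_n|_X-|\gamma_n|_Y\to\Delta(\xi,\eta). \]
Take a second sequence $\gamma_n'$ for a pair $(\xi',\eta')$, the four points being distinct and outside $Z$. Then $\gamma_n\gamma_n'$ is a sequence for $(\xi',\eta)$. Also $|\gamma_n\gamma_n'|_Y=|\gamma_n|_Y+|\gamma_n'|_Y+\hat c(\xi,\eta')+o(1)$, and likewise in $X$. Therefore
\[ \Delta(\xi',\eta)=\Delta(\xi,\eta)+\Delta(\xi',\eta')-\Delta(\xi,\eta'). \]
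Since $\Delta$ is symmetric, $u(\xi)=\frac12(\Delta(\xi,\zeta)+\Delta(\xi,\zeta')-\Delta(\zeta,\zeta'))$ does not depend on $\zeta,\zeta'$, and $\Delta(\xi,\eta)=u(\xi)+u(\eta)$. Put $b_\xi=\hat b_\xi-u(\xi)$. The required identity then holds off $Z$.

Now fix $y\in Y$ and $\xi_0\in\Sinf$. Choose $\eta_-,\eta_+\notin Z$ on either side of $\xi_0$, so close to it that $y$ lies outside the small side of every geodesic with both ends in $[\eta_-,\eta_+]$. Given distinct $\xi,\xi'\notin Z$ interior to this arc, pick $\eta\in\{\eta_-,\eta_+\}$ with $\xi'$ between $\xi$ and $\eta$. A ray from $y$ to $\xi'$ crosses every geodesic from $\eta$ to $\xi$, so (\ref{E:sandwich}) gives
\[ b_\xi(y)-b_{\xi'}(y)\le c(\eta,\xi)-c(\eta,\xi'). \]
The right side tends to zero as $\xi,\xi'\to\xi_0$. Hence $b_\xi$ extends continuously to all of $\Sinf$. The limits are Busemann functions. The identity for the minima persists, because for nearby pairs these minima are attained in a common compact set.

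Finally, for $\xi\notin Z$ the function $b_{\gamma\xi}(\gamma y)-b_\xi(y)$ is a constant $k_W(\gamma,\xi)$ on each $W$. In both cases $k_W(\gamma,\xi)+k_W(\gamma,\eta)=c(\gamma\xi,\gamma\eta)-c(\xi,\eta)$. Using three points we get $k_X=k_Y$, and this extends to all $\xi$ by continuity.
\end{proof}

We now regard $b_\xi$ as a function on $X\sqcup Y$. For $y,y'\in W$, Lemma~\ref{L:planar}(a) shows that
\begin{equation}\label{E:unimodal}
\begin{gathered}
\xi\mapsto b_\xi(y)-b_\xi(y')\text{ is monotone on each of the two arcs}\\
\text{joining a maximum point to a minimum point.}
\end{gathered}
\end{equation}

For $g=(g^-,g^+)\in\G$, a \emph{line of $g$} in $W$ is a $(b_{g^-},b_{g^+})$--line $l$, parameterized so that $b_{g^+}(l(t))=-t$. In $X$ these are all the geodesics from $g^-$ to $g^+$. Limits of lines are lines. If we replace a segment of a line by any geodesic with the same endpoints, or a forward ray by any $b_{g^+}$--ray from the same point, we obtain a line of the same pair.

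Write $\bar g=(g^+,g^-)$. The \emph{left arc} of $g$ is the open arc running counterclockwise from $g^+$ to $g^-$, and the \emph{right arc} is the other one. Each line of $g$ divides the disk into corresponding left and right sides. Let $\G_g$ be the set of pairs $g'$ with $g'^-$ in the right arc and $g'^+$ in the left arc of $g$.

\section{Geodesic currents}\label{sec:currents}

\subsection{The Liouville current and touching}

For $\xi,\xi',\eta,\eta'$ in counterclockwise order, define
\[ L\big([\xi,\xi']\times[\eta,\eta']\big)=c(\xi,\eta)+c(\xi',\eta')-c(\xi,\eta')-c(\xi',\eta). \]
Lines of $(\xi,\eta)$ and $(\xi',\eta')$ cross at some point $z$. Evaluating $b_\xi+b_{\xi'}+b_\eta+b_{\eta'}$ at $z$ shows that this number is nonnegative. As $c$ is continuous, $L$ extends to a Radon measure on $\G$, and the pairs with a given endpoint form a null set. The measure is invariant under $\Gamma$ and under $g\mapsto\bar g$. It is thus a geodesic current in the sense of Bonahon \cite{Bon88}, which we call the \emph{Liouville current}. See \cite{MT} for currents attached to more general length functions. ``Almost every pair'' always refers to $L$.

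Say that two pairs \emph{touch} if they share an endpoint or have lines that meet.

\begin{lemma}\label{L:touch}
Two pairs touch in $X$ if and only if they touch in $Y$.
\end{lemma}
\begin{proof}
Linked pairs always touch. It remains to consider $(\xi,\eta')$ and $(\xi',\eta)$, in the notation above. If they have lines that meet, evaluating the sum of the four Busemann functions at a common point shows that the box has measure zero. Conversely, if the box has measure zero, then the crossing point $z$ minimizes both $b_\xi+b_{\eta'}$ and $b_{\xi'}+b_\eta$, so it lies on lines of both pairs. This criterion involves only $L$.
\end{proof}

\subsection{Coordinates in the $\CAT(0)$ surface}

\begin{proposition}\label{P:coordX}
Let $\alpha$ be a line of $g$ in $X$. There is a conull subset of $\G_g$ on which the following hold.
\begin{enumerate}
\item[(a)] Each pair has exactly one line in $X$. It meets $\alpha$ in a single regular point $\alpha(t_X)$, at an angle $\theta_X\in(0,\pi)$.
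\item[(b)] The map $(t_X,\theta_X)$ is injective, and it carries $L$ to $\sin\theta\,d\theta\,dt$ on $\R\times(0,\pi)$.
\item[(c)] Distinct pairs with the same $\theta_X$ do not touch.
\end{enumerate}
\end{proposition}
\begin{proof}
For $\eta$ in the left arc, $\xi$ in the right arc and $\alpha(t)$ regular, put
\[ p_\eta(t)=-(b_\eta\circ\alpha)'(t),\qquad q_\xi(t)=(b_\xi\circ\alpha)'(t). \]
By (\ref{E:firstvar}) and (\ref{E:unimodal}), each of these is continuous and nonincreasing from $1$ to $-1$ as its index runs counterclockwise over its arc. So for all but countably many $p\in(-1,1)$ there is exactly one pair $g(t,p)=(\xi,\eta)\in\G_g$ with $p_\eta(t)=q_\xi(t)=p$.

For any $(\xi,\eta)\in\G_g$, the convex function $(b_\xi+b_\eta)\circ\alpha$ has derivative $q_\xi-p_\eta$. Its minimum is $c(\xi,\eta)$, since a line of $(\xi,\eta)$ crosses $\alpha$. Hence
\begin{equation}\label{E:critical}
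p_\eta(t)=q_\xi(t)\quad\Longrightarrow\quad\alpha(t)\text{ lies on a line of }(\xi,\eta).
\end{equation}
Also, for large $T$, with $s_+=\max(s,0)$,
\[ c(\xi,\eta)=(b_\xi+b_\eta)(\alpha(T))-\int_{-T}^T(q_\xi-p_\eta)_+\,dt. \]
Substitute this in the definition of $L$, and use the identity
\[ (q-p')_+-(q-p)_+-(q'-p')_++(q'-p)_+=\big|[p',p]\cap[q',q]\big|, \]
valid for $p'\le p$ and $q'\le q$. For every box in $\G_g$ we get
\[ L\big([\xi,\xi']\times[\eta,\eta']\big)=\int_\R\big|[p_{\eta'}(t),p_\eta(t)]\cap[q_{\xi'}(t),q_\xi(t)]\big|\,dt. \]
This says that $(t,p)\mapsto g(t,p)$ carries $dt\,dp$ to $L|_{\G_g}$.

By (\ref{E:critical}), $g(t,p)$ has a line $l$ through $\alpha(t)$, and its angle with $\alpha$ is $\arccos p$. As this angle is neither $0$ nor $\pi$, $l$ meets $\alpha$ only once. By Lemma~\ref{L:wide} and Fubini's theorem, for almost every $(t,p)$ neither ray of $l$ from $\alpha(t)$ is wide. We keep only these $(t,p)$. By the flat strip theorem \cite[II.2.13]{BH}, $l$ is then the only line of $g(t,p)$. This proves (a) and (b).

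For (c), take two such lines with the same angle $\theta$ and different $t$. If they met, they would form with $\alpha$ a triangle with base angles $\theta$ and $\pi-\theta$, contradicting comparison. If they shared an endpoint, two of their rays would bound a flat half-strip \cite[II.9.3]{BH}, and so would be wide.
\end{proof}

\begin{corollary}\label{C:null}
A Borel set $A\subset\G$ of pairwise touching pairs has $L(A)=0$.
\end{corollary}
\begin{proof}
Countably many sets $\G_g$ cover $\G$. In each, after discarding a null set, $A$ contains at most one pair with any given $\theta_X$. Apply Fubini's theorem.
\end{proof}

\subsection{The Crofton formula}

For $y\in W$, let $C_y$ be the set of pairs $g$ such that $y$ lies on or to the left of some line of $g$, and also on or to the right of some line of $g$. If $g\notin C_y$, then $y$ is strictly to the left of all lines of $g$ or strictly to the right of all of them. Set $h_y(g)=1$ in the first case and $h_y(g)=0$ in the second.

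\begin{lemma}\label{L:pencil}
Let $y\in W$.
\begin{enumerate}
\item[(a)] $C_y$ is compact and $L(C_y)=0$.
\item[(b)] Fix $\eta$ and order $\Sinf\setminus\{\eta\}$ counterclockwise. Then $\{\xi\mid(\xi,\eta)\in C_y\}$ is a nonempty closed arc, possibly a point. We have $h_y(\xi,\eta)=0$ before this arc and $h_y(\xi,\eta)=1$ after it.
\item[(c)] Almost every pair has exactly one line in $W$. For a given line $\alpha$, the line of almost every pair meets $\alpha$ at most once.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The set $C_y$ is closed because limits of lines are lines, and it contains no pair with very close endpoints. Let $g,g'\in C_y$ be unlinked, with four distinct endpoints. Choose a line of each so that $y$ lies in its closed side facing away from the other pair. If the two lines were disjoint, these closed sides would be disjoint. So $C_y$ is pairwise touching, and Lemma~\ref{L:touch} and Corollary~\ref{C:null} apply.

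(b) Suppose $y$ is on or to the right of a line $l'$ of $(\xi',\eta)$, and $\xi$ precedes $\xi'$. Follow a line of $(\xi,\eta)$ until it first meets $l'$, if it does, and then follow $l'$. The result is a line of $(\xi,\eta)$ with $y$ on it or to its right. So the points $\xi$ admitting such a line form a closed initial segment. Those admitting a line with $y$ on it or to its left likewise form a closed final segment. The two segments are nonempty and cover $\Sinf\setminus\{\eta\}$.

(c) A pair with two lines belongs to $C_y$ for all $y$ in an open set, hence for some $y$ in a fixed countable dense set. If the unique line of a pair meets $\alpha$ twice, it contains a segment of $\alpha$, so the pair belongs to $C_{\alpha(t)}$ for some rational $t$.
\end{proof}

\begin{proposition}\label{P:crofton}
For all $y,y'\in X\sqcup Y$ and every counterclockwise arc $J=[\eta,\eta']$,
\[ \big(b_{\eta'}(y)-b_\eta(y)\big)-\big(b_{\eta'}(y')-b_\eta(y')\big)=\int_{\{g^+\in J\}}(h_{y'}-h_y)\,dL. \]
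Moreover, if $y\in W$ lies on some line, then it lies on a line ending at any given point of $\Sinf$.
\end{proposition}
\begin{proof}
Put $D(\xi,\zeta)=b_\xi(y)+b_\zeta(y)-c(\xi,\zeta)\ge0$. If $(\xi,\zeta)\in C_y$, then a ray from $y$ to any third point meets a suitable line of $(\xi,\zeta)$. So by (\ref{E:sandwich}),
\begin{equation}\label{E:argmin}
\zeta\text{ minimizes }D(\xi,\cdot)\quad\text{and}\quad\xi\text{ minimizes }D(\cdot,\zeta).
\end{equation}

Identify $\Sinf$ with a round circle. Choose $\lambda>0$ so that the endpoints of each pair in $C_y\cup C_{y'}$ are more than $2\lambda$ apart. Both sides of the formula are additive in $J$, so we may assume $J$ has length at most $\lambda$. Let $\xi_0$ be the point at distance $\lambda$ counterclockwise from $\eta'$.

For a subarc $I=[\zeta,\zeta']$ of $J$, put $w(\xi)=c(\xi,\zeta')-c(\xi,\zeta)$. This function is nondecreasing off $I$, with increments $L([\xi,\xi']\times I)$. Let $[\xi_1,\xi_2]$ be the smallest arc disjoint from $J$ that contains $g^-$ for all $g\in C_y$ with $g^+\in I$. Consider the two quantities
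\[ U(I)=b_{\zeta'}(y)-b_\zeta(y),\qquad V(I)=w(\xi_0)+L\{g\mid g^+\in I,\ g^-\text{ after }\xi_0,\ h_y(g)=0\}. \]
Choose $(\xi,\zeta),(\xi',\zeta')\in C_y$. By (\ref{E:argmin}), $w(\xi)\le U(I)\le w(\xi')$. By Lemma~\ref{L:pencil}(b), $w(\xi_1)\le V(I)\le w(\xi_2)$. Hence
\[ |U(I)-V(I)|\le w(\xi_2)-w(\xi_1)=L([\xi_1,\xi_2]\times I). \]
Sum over a partition of $J$. As the mesh tends to zero, the boxes $[\xi_1,\xi_2]\times I$ lie in arbitrarily small neighborhoods of $C_y$, because $C_y$ is compact and its fibers are arcs. Their total measure therefore tends to zero. Since $U$ and $V$ are additive, $U(J)=V(J)$. Subtracting the same identity for $y'$ gives the formula.

For the last assertion let $e(\zeta)=\min D(\cdot,\zeta)$. With the same notation, (\ref{E:argmin}) gives
\[ U(I)-w(\xi')\le e(\zeta')-e(\zeta)\le U(I)-w(\xi). \]
So $|e(\zeta')-e(\zeta)|\le L([\xi_1,\xi_2]\times I)$, and summing shows that $e$ is constant. But $e(\zeta)=0$ exactly when $y$ lies on a line ending at $\zeta$.
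\end{proof}

If $\alpha$ is a line of $g$ in $W$, then the line of almost every $g'\in\G_g$ meets $\alpha$ at a single point, which we write as $\alpha(t_W(g'))$.

\begin{corollary}\label{C:crofton}
\begin{enumerate}
\item[(a)] For $y,y'\in Y$ we have $L\{h_y\ne h_{y'}\}\le4d(y,y')$.
\item[(b)] Let $\alpha$ be a line of $g$ in $W$, let $t<t'$, and let $\eta$ lie in the closed left arc of $g$. The pairs $g'\in\G_g$ with $t<t_W(g')<t'$ and $g'^+\in[g^+,\eta]$ have measure
\[ (t'-t)-\big(b_\eta(\alpha(t))-b_\eta(\alpha(t'))\big). \]
In particular $t_W$ carries $L|_{\G_g}$ to $2\,dt$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma~\ref{L:pencil}(b), $h_{y'}-h_y$ does not take both signs on pairs with a given forward endpoint. So the measure in (a) is the total variation of $\eta\mapsto b_\eta(y)-b_\eta(y')$. This is at most $4d(y,y')$ by (\ref{E:unimodal}).

For (b), apply Proposition~\ref{P:crofton} to $y=\alpha(t)$, $y'=\alpha(t')$ and $J=[g^+,\eta]$. By Lemma~\ref{L:pencil}(c), for almost every $g'$ with $g'^+\in J$, the integrand is $-1$ if $g'\in\G_g$ and $t<t_W(g')<t'$, and is $0$ otherwise.
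\end{proof}

\section{Angles}\label{sec:angles}

From now on $d\in\Euc(S)$. Let $T=\G\times\R$, with the measure $m=L\times dt$. For almost every $(g,t)$, let $\pi_W(g,t)$ be the point at time $t$ on the unique line of $g$ in $W$. The action $\gamma(g,t)=(\gamma g,t-k(\gamma,g^+))$ preserves $m$ and makes both maps $\pi_W$ equivariant. The preimage of a bounded fundamental domain in $W$ is a fundamental domain of finite measure in $T$.

\subsection{Euclidean points}

\begin{lemma}\label{L:ae}
For almost every $z\in T$, the point $\pi_Y(z)$ is Euclidean.
\end{lemma}
\begin{proof}
Let $N$ now denote the non-Euclidean points of $Y$. If $\HH^1(N)=0$, then $N$ meets each line in a null set. So assume that $\HH^2$ is locally finite and $\HH^2(N)=0$. Put $\nu=(\pi_Y)_*m$. We first show that, with an absolute constant $C$,
\begin{equation}\label{E:ball}
\nu(B(y,r))\le C\,\HH^2(B(y,2r)).
\end{equation}
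By Eilenberg's inequality \cite[2.10.25]{Fed}, for some $\rho\in(r,2r)$ the sphere of radius $\rho$ about $y$ has $\HH^1$--measure at most $2\HH^2(B(y,2r))/r$. Some component $K$ of this compact set separates the connected open ball $B(y,r)$ from infinity \cite[Chapter V]{New}. The continuum $K$ is the image of a curve of length at most $2\HH^1(K)$ \cite[\S4.4]{AT}.

A line meeting $B(y,r)$ has points of $K$ strictly on both sides, since otherwise one of its open sides would connect the ball to infinity. So almost every such line separates two consecutive points in every sufficiently fine dyadic subdivision of the curve. By Corollary~\ref{C:crofton}(a) and Fatou's lemma, these lines have measure at most $8\HH^1(K)$. Each spends time at most $2r$ in the ball, and (\ref{E:ball}) follows.

Let $N_1$ be the set of $y\in N$ with $\nu(B(y,r))=O(r^2)$ as $r\to0$. Since $\HH^2(N_1)=0$, the definition of Hausdorff measure gives $\nu(N_1)=0$. At each $y\in N\setminus N_1$ there are arbitrarily small $r$ with $\nu(B(y,10r))\le10^3\nu(B(y,r))$, for otherwise $\nu(B(y,r))=O(r^3)$. Let $O\supset N$ be open. The $5r$--covering lemma gives disjoint balls $B(y_i,2r_i)\subset O$, with $r_i$ of this kind, such that the balls $B(y_i,10r_i)$ cover $N\setminus N_1$. By (\ref{E:ball}), $\nu(N\setminus N_1)\le10^3C\,\HH^2(O)$, which can be made arbitrarily small.
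\end{proof}

A \emph{blow-up} at $y\in W$ is an ultralimit of the rescalings $(W,d/r_j,y)$ for a sequence $r_j\to0$. At a Euclidean point every blow-up is a copy of $\R^2$.

\begin{lemma}\label{L:blowup}
Let $y$ be a Euclidean point on a line, and fix a blow-up at $y$. For each $\eta\in\Sinf$, the limit of $(b_\eta-b_\eta(y))/r_j$ is $-\langle v_\eta,\cdot\rangle$ for a unit vector $v_\eta$. If $g$ has a line through $y$, its limit has direction $v_{g^+}=-v_{g^-}$, and whenever $g^+,\eta,\zeta,g^-$ are in cyclic order,
\begin{equation}\label{E:add}
\angle(v_{g^+},v_\zeta)=\angle(v_{g^+},v_\eta)+\angle(v_\eta,v_\zeta).
\end{equation}
\end{lemma}
\begin{proof}
By Proposition~\ref{P:crofton}, $y$ lies on a line ending at $\eta$. So the limit function is $1$--Lipschitz and decreases at unit speed along a whole straight line. Such a function on $\R^2$ is affine, and its gradient is parallel to that line. This proves everything except (\ref{E:add}).

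Passing to the limit in Lemma~\ref{L:planar}(a), no linear function strictly separates the chord $[v_{g^+},v_\zeta]$ from the chord $[v_\eta,-v_{g^+}]$. So these chords meet. Either $v_\zeta=-v_{g^+}$, or $v_\eta$ lies on the shorter closed arc from $v_{g^+}$ to $v_\zeta$. Both cases give (\ref{E:add}).
\end{proof}

At a regular point of $X$, the angles in this lemma are the usual Alexandrov angles.

\subsection{Coordinates in the second surface}

Let $P=\{(g,g')\mid g'\in\G_g\}$, with the measure $L\times L$. The bijection $\sigma(g,g')=(g',\bar g)$ of $P$ preserves this measure.

\begin{proposition}\label{P:coordY}
For almost every $(g,g')\in P$, the lines of $g$ and $g'$ in $Y$ cross at a Euclidean point, and they make the same angle $\theta_Y$ in every blow-up there. For almost every $g$, with line $\alpha$, the map $(t_Y,\theta_Y)$ carries $L|_{\G_g}$ to $\sin\theta\,d\theta\,dt$. For almost every $(t,\theta)$, exactly one pair in $\G_g$ has a line through $\alpha(t)$ that makes angle $\theta$ with $\alpha$ in every blow-up.
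\end{proposition}
\begin{proof}
Fix a countable dense set $\Xi\subset\Sinf$. Call $(g,t)$ \emph{good} if $\alpha(t)$ is Euclidean and $b_\eta\circ\alpha$ is differentiable at $t$ for all $\eta\in\Xi$. By Lemma~\ref{L:ae}, almost every $(g,t)$ is good. By Corollary~\ref{C:crofton}(b) and the invariance under $\sigma$, for almost every $(g,g')$ both lines are good at their crossing point.

For such a pair choose $\eta\in\Xi$ between $g^+$ and $g'^+$. In any blow-up, $\angle(v_{g^+},v_\eta)$ and $\angle(v_\eta,v_{g'^+})$ are determined by the derivatives of $b_\eta$ along the two lines. By (\ref{E:add}), $\theta_Y=\angle(v_{g^+},v_{g'^+})$ is therefore independent of the blow-up. It follows that the following derivatives exist:
\begin{equation}\label{E:deriv}
-(b_{g'^+}\circ\alpha)'(t_Y)=(b_{g'^-}\circ\alpha)'(t_Y)=\cos\theta_Y.
\end{equation}

For an interval $I=[t,t']$, let $p_I(\eta)=\big(b_\eta(\alpha(t))-b_\eta(\alpha(t'))\big)/|I|$. On the closed left arc of $g$ this function is continuous and nonincreasing from $1$ to $-1$. By Corollary~\ref{C:crofton}(b),
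\[ L\{g'\in\G_g\mid t_Y\in I,\ g'^+\in[g^+,\eta]\}=|I|\,(1-p_I(\eta)). \]
So $p_I(g'^+)$ is uniformly distributed over $[-1,1]$ on the set $\{t_Y\in I\}$. Let $p_n(g')=p_I(g'^+)$, where $I$ is the dyadic interval of length $2^{-n}$ containing $t_Y(g')$. For each dyadic interval $I_0$ and all large $n$, $p_n$ is uniformly distributed on $\{t_Y\in I_0\}$. By (\ref{E:deriv}), $p_n\to\cos\theta_Y$ almost everywhere. Hence $(t_Y,\cos\theta_Y)$ carries $L|_{\G_g}$ to $dt\,dp$.

In particular almost every $(t,\theta)$ is realized by some pair. For fixed $t$, the function $\eta\mapsto(b_\eta\circ\alpha)'(t)$, where defined, is monotone on each arc of $g$, by (\ref{E:unimodal}). So on each arc it takes all but countably many values at most once. Any pair as in the last assertion satisfies (\ref{E:deriv}), and uniqueness follows.
\end{proof}

\subsection{Comparing angles}

We now adapt Otal's averaging argument \cite{Otal}. By Proposition~\ref{P:coordY}, the map $(g,g')\mapsto((g,t_Y),\theta_Y)$ identifies $P$, up to null sets, with $T\times(0,\pi)$ carrying the measure $m\times\sin\theta\,d\theta$. If $(g,g')$ corresponds to $(z,\theta)$, put
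\[ R_\theta z=(g',t'),\qquad a(z,\theta)=\theta_X(g,g'), \]
where $t'$ is the time at which the line of $g'$ in $Y$ passes through $\pi_Y(z)$.

In these coordinates $\sigma(z,\theta)=(R_\theta z,\pi-\theta)$. Hence $(z,\theta)\mapsto(R_\theta z,\theta)$ is a $\Gamma$--equivariant bijection preserving $m\times d\theta$, and
\begin{equation}\label{E:flip}
a(R_\theta z,\pi-\theta)=\pi-a(z,\theta).
\end{equation}

\begin{proposition}\label{P:angles}
We have $\theta_X=\theta_Y$ almost everywhere on $P$. For almost every $z\in T$ and almost all $\theta<\theta''$, the lines in $X$ of the pairs underlying $z$, $R_\theta z$ and $R_{\theta''}z$ are concurrent or bound a Euclidean triangle.
\end{proposition}
\begin{proof}
We first check that $R_{\theta'}R_\theta z=R_{\theta+\theta'}z$ for almost every $(z,\theta,\theta')$ with $\theta+\theta'<\pi$. Let $g,g',g''$ be the pairs underlying $z$, $R_\theta z$ and $R_{\theta'}R_\theta z$. Their lines all pass through $\pi_Y(z)$. Both $g''^+$ and $g^-$ lie in the left arc of $g'$. If $g''^+$ did not strictly precede $g^-$, then (\ref{E:add}) for the line of $g'$ would give $\theta'\ge\pi-\theta$. So $g^+,g'^+,g''^+,g^-$ are in counterclockwise order, and by (\ref{E:add}) the lines of $g$ and $g''$ make angle $\theta+\theta'$ in every blow-up. The same reasoning for the backward endpoints shows that $g''\in\G_g$. The uniqueness in Proposition~\ref{P:coordY} finishes the check.

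For almost every such triple, the three lines in $X$ cross pairwise at single regular points. We claim that
\begin{equation}\label{E:super}
a(z,\theta)+a(R_\theta z,\theta')\le a(z,\theta+\theta').
\end{equation}
If the lines are concurrent, equality holds by (\ref{E:add}). Otherwise they bound a triangle lying to the left of $g$ and $g''$ and to the right of $g'$, or the reverse. Its angles are $a(z,\theta)$, $a(R_\theta z,\theta')$ and $\pi-a(z,\theta+\theta')$. Their sum is at most $\pi$, and equality forces the triangle to be Euclidean \cite[II.2.9]{BH}. This proves (\ref{E:super}), and reduces the second assertion to the first.

Write $\langle\cdot\rangle$ for the mean over $T/\Gamma$, and put $F(\theta)=\langle a(\cdot,\theta)\rangle-\theta$. By (\ref{E:flip}) and (\ref{E:super}), almost everywhere,
\[ F(\pi-\theta)=-F(\theta),\qquad F(\theta)+F(\theta')+F(\pi-\theta-\theta')\le0. \]
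Multiply the inequality by $\sin\theta\sin\theta'\sin(\theta+\theta')$ and integrate over $\theta+\theta'<\pi$. By symmetry in the three angles, $\int_0^\pi F\mu\,d\theta\le0$, where
\[ \mu(\theta)=\sin\theta\int_0^{\pi-\theta}\sin\theta'\sin(\theta+\theta')\,d\theta'=\tfrac12\sin\theta\,\big((\pi-\theta)\cos\theta+\sin\theta\big). \]
Since $\mu(\theta)-\mu(\pi-\theta)=\frac\pi2\sin\theta\cos\theta$, this says
\begin{equation}\label{E:neg}
\int_0^\pi F(\theta)\sin\theta\cos\theta\,d\theta\le0.
\end{equation}

By Propositions~\ref{P:coordX} and~\ref{P:coordY}, $\theta_X$ and $\theta_Y$ have the same distribution on the finite measure space $P/\Gamma$, namely a multiple of $\sin\theta\,d\theta$. So $\int_0^\pi\langle\sin a(\cdot,\theta)\rangle\sin\theta\,d\theta=\int_0^\pi\sin^2\theta\,d\theta$, and therefore
\[ \int_0^\pi\big\langle\sin\theta+(a-\theta)\cos\theta-\sin a\big\rangle\sin\theta\,d\theta=\int_0^\pi F(\theta)\sin\theta\cos\theta\,d\theta. \]
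The sine is strictly concave on $[0,\pi]$, so the expression in brackets is nonnegative and vanishes only when $a=\theta$. By (\ref{E:neg}), $a(z,\theta)=\theta$ almost everywhere.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:end}

We first show that lines which are concurrent in $Y$ correspond to lines which are concurrent in $X$.

\begin{proposition}\label{P:points}
For almost every $z\in T$ we have $b_\xi(\pi_Y(z))=b_\xi(\pi_X(z))$ for all $\xi\in\Sinf$.
\end{proposition}
\begin{proof}
Fix $g$ outside a null set, with unique lines $\alpha_X$ and $\alpha_Y$. We have two coordinate systems $(t_X,\theta)$ and $(t_Y,\theta)$ on $\G_g$. They have the same second coordinate, and both carry $L$ to $\sin\theta\,d\theta\,dt$. So for almost every $\theta$ the map $t_X\mapsto t_Y$ preserves Lebesgue measure. By Proposition~\ref{P:coordX}(c) and Lemma~\ref{L:touch}, distinct pairs with the same $\theta$ have disjoint lines in both surfaces. These lines cross $\alpha_X$ and $\alpha_Y$ in the order dictated by their endpoints. So $t_X\mapsto t_Y$ is increasing on a conull set. Being measure preserving, it is a translation:
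\[ t_Y=t_X+\delta(\theta). \]

We claim that $\delta$ is almost everywhere constant. If not, Proposition~\ref{P:angles} and Fubini's theorem give $\theta<\theta''$ with $\delta(\theta)\ne\delta(\theta'')$ such that, for almost every $t$, the lines in $X$ of $g$, $R_\theta(g,t)$ and $R_{\theta''}(g,t)$ bound a Euclidean triangle. Its base runs from $\alpha_X(t-\delta(\theta))$ to $\alpha_X(t-\delta(\theta''))$, and its base angles do not depend on $t$. These triangles are congruent. They all lie on the same side of $\alpha_X$, determined by the sign of $\delta(\theta)-\delta(\theta'')$.

Thus there is $\lambda>0$ such that, for a dense set of $s$, an isometrically embedded Euclidean square stands on $\alpha_X([s,s+\lambda])$ on that side. By invariance of domain, each square contains a one-sided neighborhood of every interior point of its base. Geodesics do not branch inside a square, so overlapping squares agree above the common part of their bases. Their top sides therefore form a local geodesic, hence a geodesic, at distance $\lambda$ from $\alpha_X$. This is a second line of $g$, a contradiction. So $\delta$ is constant.

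Now take $t$ outside a null set, and put $y=\alpha_Y(t)$ and $x=\alpha_X(t-\delta)$. The point $x$ is regular. For almost every $\theta$ there is a pair $g_\theta\in\G_g$ with a line through $y$, and with a line through $x$ making angle $\theta$ with $\alpha_X$. We show that $h_x=h_y$ almost everywhere.

Let $g'=(\xi,\eta)\notin C_x\cup C_y$ share no endpoint with $g$. We claim that $\xi$ and $\eta$ lie in the same open arc of some pair $g_*$, which is either $g$ or one of the $g_\theta$. If $g_*=g$ does not work, we may assume $g'\in\G_g$. By (\ref{E:critical}), the angles $\angle_x(g^+,\eta)$ and $\angle_x(g^-,\xi)$ are different. These angles are monotone in $\eta$ and $\xi$, so $g_*=g_\theta$ works for any admissible $\theta$ strictly between them.

The point $y$ lies on the side of a line $l$ of $g'$ that contains the endpoints of $g_*$. Otherwise the line of $g_*$ through $y$ would meet $l$ before and after $y$, and exchanging segments would give a line of $g'$ through $y$. The same holds for $x$. Hence $h_x(g')=h_y(g')$.

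By Proposition~\ref{P:crofton}, $b_\xi(y)-b_\xi(x)$ is independent of $\xi$. Its values at $g^-$ and $g^+$ add up to $c(g)-c(g)=0$, so it vanishes. Taking $\xi=g^+$ gives $\delta=0$, so $x=\pi_X(g,t)$.
\end{proof}

\begin{theorem}\label{T:isometry}
There is a $\Gamma$--equivariant isometry $\Psi\colon Y\to X$.
\end{theorem}
\begin{proof}
Let $Y_1$ be the set of $y\in Y$ for which some $x\in X$ satisfies $b_\xi(x)=b_\xi(y)$ for all $\xi$. Geodesics in $X$ extend, so
\[ d_0(x,x')=\max_\xi|b_\xi(x)-b_\xi(x')|. \]
Hence $x=\Psi(y)$ is unique, $\Psi\colon Y_1\to X$ is $1$--Lipschitz, and $Y_1$ is closed. By Proposition~\ref{P:match}, $Y_1$ is invariant and $\Psi$ is equivariant. As $Y_1/\Gamma$ is compact, $\Psi$ is proper.

By Proposition~\ref{P:points}, for almost every $g$ the line of $g$ in $Y$ lies in $Y_1$ and maps onto the line of $g$ in $X$. By Corollary~\ref{C:crofton}(b), these lines cross any given line at a dense set of points. So $Y_1$ contains every line of $Y$. Also the closed set $\Psi(Y_1)$ contains every line of $X$, so $\Psi$ is onto.

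Let $y\in Y_1$ and $\xi\in\Sinf$. The point $\Psi(y)$ lies on a line of some pair $(\eta,\xi)$, so $y$ minimizes $b_\eta+b_\xi$. Every $b_\xi$--ray from $y$ is therefore part of a line, and lies in $Y_1$. Its image is a $1$--Lipschitz path along which $b_\xi$ decreases at unit speed. Thus $\Psi$ maps this ray isometrically onto the ray from $\Psi(y)$ to $\xi$.

Suppose $\Psi(y)=\Psi(y')=x$. Choose $\xi_1,\xi_2,\xi_3$ so that the rays from $x$ to them meet only at $x$. By Lemma~\ref{L:planar}(b), a $b_{\xi_i}$--ray from $y$ meets a $b_{\xi_j}$--ray from $y'$ for some $i\ne j$. The common point maps to $x$, so it is the initial point of both rays, and $y=y'$.

So $\Psi$ is a proper continuous bijection, hence a homeomorphism from $Y_1$ to the plane $X$. By invariance of domain $Y_1$ is open, and so $Y_1=Y$. Finally, given $y,y'\in Y$, extend the segment from $\Psi(y)$ to $\Psi(y')$ to a ray ending at some $\xi$. By injectivity, a $b_\xi$--ray from $y$ passes through $y'$ at time $d_0(\Psi(y),\Psi(y'))$. Hence $\Psi$ is an isometry.
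\end{proof}

\begin{theoremmain}
Let $d_0\in\CAT(S)$ and $d\in\Euc(S)$. If $\Lambda(d_0)=\Lambda(d)$, then $d_0=d$. In particular, $\CAT(S)$ is spectrally rigid.
\end{theoremmain}
\begin{proof}
The map of Theorem~\ref{T:isometry} descends to an isometry $(S,d)\to(S,d_0)$. By equivariance this isometry is homotopic to the identity, and homotopic homeomorphisms of $S$ are isotopic \cite{Ep}. The last assertion follows because $\CAT(S)\subset\Euc(S)$.
\end{proof}

\section{Open questions}\label{sec:questions}

The Main Theorem settles the case of nonpositive curvature. The natural statement beyond it would replace the curvature bound by uniqueness of geodesics. We have not proved this, and as far as we know it is open even for two smooth metrics without conjugate points.

\begin{question}
Let $d_0,d\in\Euc(S)$, and suppose the universal cover of $d_0$ is uniquely geodesic. Does $\Lambda(d_0)=\Lambda(d)$ imply $d_0=d$?
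\end{question}

Our argument uses the sign of the curvature in an essential way in (\ref{E:super}). For Anosov metrics, the methods of \cite{GLP} avoid this inequality but require both metrics to be Anosov. This suggests an intermediate problem.

\begin{question}
Is a smooth Anosov metric on $S$ determined by its marked length spectrum among all smooth Riemannian metrics?
\end{question}

\end{document}
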